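# Approximate Distance and Shortest-Path Oracles for Dynamic Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give distance and shortest-path oracles for changing road networks, modeled as weighted undirected graphs with no $K_h$ minor. Edges may be inserted and deleted, and any number of vertices, of any degree, may fail and recover. For a graph with $n$ vertices, $m$ edges and lengths in $[1,W]$, our oracle is deterministic, answers $(1+\varepsilon)$-approximate distance queries, and spends amortized time
$$\tau=2^{O\left(\sqrt{\log n\,\cdot\,\log(h\log(nW)/\varepsilon)}\right)}$$
per update or query. It uses $O(m+\tau)$ space and reports a path in additional time linear in its number of vertices. A subpolynomial bound was previously known for planar graphs under edge updates. For constant $\varepsilon$ and polynomial $W$, our bound is $n^{o(1)}$ whenever $h=n^{o(1)}$. This range cannot be enlarged: under the OMv conjecture, every efficiently constructible family of graphs with clique minors of polynomial size requires polynomial time per operation.

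## 1 Introduction

A route planner answers many shortest-path queries on one large network, and running Dijkstra's algorithm for each query is too slow. The usual remedy is to preprocess the network into a *distance oracle*, which returns the distance between two vertices, or a *shortest-path oracle*, which returns a path. A real network, however, does not stay as it was during preprocessing. Travel times change, roads open and close, and junctions go out of service. We ask which networks admit fast $(1+\varepsilon)$-approximate oracles under all of these changes.

| | Graphs | Changes | Stretch | Time |
|---|---|---|---|---|
| [CSO23] | fault-tolerant Euclidean $t$-spanners | at most $f$ vertex failures | $1+\varepsilon$ | $O(t^8f^4)$ per query |
| [Lon26] | general | at most $f$ vertex failures | $O(k^6)$ | $\tilde O(f^5n^{1/k})$ per query |
| [ACG12] | planar | edge updates | $1+\varepsilon$ | $\tilde O(\sqrt n)$ |
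| [FGPP24] | planar | edge updates | $1+\varepsilon$ | $n^{o(1)}$ |
| [CC25] | minor-free | edge updates, all known in advance | $1+\varepsilon$ | $\mathrm{polylog}\,n$ |
| **This paper** | minor-free | edge updates, vertex failures and recoveries | $1+\varepsilon$ | $2^{O(\sqrt{\log n\log\log n})}$ amortized |

*Table 1. Bounds for constant $\varepsilon$, a fixed excluded minor and polynomially bounded lengths.*

**Failures and updates.** Two lines of work deal with changing networks. A *fault-tolerant* oracle receives at most $f$ failures together with a query. For vertex failures in general graphs, Duan, Gu and Ren [DGR21] obtained stretch $1+\varepsilon$ with superquadratic space, and Long [Lon26] obtained almost linear space with large constant stretch. Cho, Shin and Oh [CSO23] asked for compact oracles for road networks. They obtained stretch $1+\varepsilon$ and space $(tf/\varepsilon)^{O(f)}n\log n$ for graphs that remain Euclidean $t$-spanners after any $f$ failures, and presented this as a step towards routing in dynamic networks.

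A *fully dynamic* oracle handles an unbounded sequence of changes. For planar graphs and stretch $1+\varepsilon$, the time per operation went from $\tilde O(n^{2/3})$ [KS98] to $\tilde O(\sqrt n)$ [ACG12] and then to $n^{o(1)}$ [FGPP24]. The last result rests on the planar emulators of Chang, Krauthgamer and Tan [CKT22], whose construction depends on an embedding. Chang and Conroy [CC25] built near-linear-size distance-approximating minors for minor-free graphs and derived an oracle for update sequences known in advance. To our knowledge, no subpolynomial bound was known for minor-free graphs when the updates arrive online.

**Theoretical model.** Bridges and tunnels make road networks nonplanar, and a few closures can force a long detour. We therefore assume no embedding, no coordinates and no bound on detours, only an excluded clique minor.

The input is a simple undirected graph $G$ on $n$ vertices with integer lengths in $[1,W]$. Each vertex is *active* or *failed*, and $F$ is the current set of failed vertices. An *operation* is one of the following:

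- the insertion or deletion of an edge;
- the failure or recovery of a vertex;
- a query for a $(1+\varepsilon)$-approximate distance or shortest path between two active vertices in $G-F$.

A change of length is a deletion followed by an insertion. At all times $G$, including its failed vertices, is $K_h$-minor-free and has at most $m$ edges. One may always take $m=O(hn\sqrt{\log h})$ [Kos84]. This model is incomparable with that of [CSO23], since a Euclidean spanner can have large clique minors.

**Our result.** We give a deterministic oracle that executes any $U$ operations in total time $O((m+U)\tau)$, preprocessing included, with $\tau$ as in the abstract (Theorem 2). Reporting a path with $\mathsf{sol}$ vertices takes additional time $O(\mathsf{sol})$. The cost of a failure does not depend on the degree of the vertex, and the space $O(m+\tau)$ does not depend on the number of failures.

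We also show that clique minors are the only obstacle. Under the OMv conjecture, every efficiently constructible family of graphs with $K_h$ minors and $h^{O(1)}$ vertices requires time $h^{1-o(1)}$ per operation (Theorem 3). Thus the size of the largest clique minor separates subpolynomial from polynomial time. The proofs use neither shortest-path separators nor the graph minor structure theorem.

**Related work.** In general graphs, update time $n^{\gamma}$ for an arbitrarily small constant $\gamma$ is known with large constant stretch [HLS24]. Exact distances require polynomial time under standard conjectures even in planar graphs [AD16]. Recent dynamic results for related problems concern minimum cuts in planar graphs [FGM+26] and reachability in planar and minor-free digraphs [KW26].

Several of our ingredients have precedents. Periodically rebuilt hierarchies of vertex sparsifiers appear in [CGH+20, FGPP24]. Sparsifying the pieces of a division, so that the result is again planar or minor-free, is used in [CKT22, CC25]. Rerouting paths so that they cross sparsely is the main idea of [CC25], where it is done statically along path separators. Our lazy repair rule follows the greedy spanner [ADD+93] and its dynamic version [BSS22]. Our centers recall the superclustering of [EP04], and the empty region around our paths recalls the diamond property of [DJ89]. Finding a clique minor by random routing is due to [BLR10], with versions for intersection graphs and induced minors in [Lee17, KL24]. Our lower bound places a standard gadget of [HKNS15] inside a clique minor. The new parts are the bound on irredundant paths in Section 3 and the structure of Sections 4 and 5.

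## 2 Preliminaries

Logarithms are to base 2. We assume $h\ge4$, $\varepsilon\le1$ and $n\le m\le n^2$, and use a word RAM with words of $\Omega(\log(nW/\varepsilon))$ bits. Graphs other than the input may have parallel edges. For a path $P$, we write $|P|$ for its length and $P[x,y]$ for its subpath between $x$ and $y$. Throughout,
$$\ell=\lceil\log(nW)\rceil,\qquad \lambda=h\ell/\varepsilon,\qquad \delta=1/\lceil 4\varepsilon^{-1}\log n\rceil .$$

### 2.1 Generalization Lemma

We reduce the problem to one on small graphs, in which polynomial running time is affordable and only the number of changes to the output matters.

A *piece* is a $K_h$-minor-free graph $R$ with at most $n^2$ edges and initially no isolated vertices. Its lengths are positive integers, and all its paths are shorter than $2^\ell$. Each vertex is *open*, *blocked* or a *terminal*. A piece undergoes two kinds of operations. A *promotion* turns an open or blocked vertex into a terminal. A *deletion* removes an edge whose two ends are terminals.

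A walk is *free* if all its internal vertices are open. Let $\hat d(u,v)$ be the minimum length of a free path from $u$ to $v$ in $R$, and let $\hat d_H(u,v)$ be the same quantity in a subgraph $H$. A free walk contains a free path between its ends, and two free walks joined at an open vertex form a free walk. The values $\hat d(u,v)$ never decrease.

We borrow the word *kernel* from [CSO23], with a different definition.

**Definition 1.** A *kernel* of $R$ is a set $J$ of free paths with the following properties.

- **(K1)** The paths are edge-disjoint, and no internal vertex of one lies on another.
- **(K2)** Any two terminals $u,v$ with $\hat d(u,v)<\infty$ are joined by a free path of length at most $(1+\delta)\hat d(u,v)$ that is a concatenation of members of $J$.

We regard each member of $J$ as a single edge of the same length.

**Definition 2.** A *kernel structure with recourse $\Gamma$* is a deterministic algorithm that maintains a kernel of a piece with $r$ edges in total time $\mathrm{poly}(r,\ell)$. At every moment, the number of edges inserted into or deleted from the kernel so far, initial edges included, must be at most $\Gamma k$. Here $k$ is the number of terminals plus the number of edges deleted from the piece.

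The following lemma turns such a structure into an oracle. It is proved in Section 8.

**Lemma 1.** *Suppose there is a kernel structure with recourse $\Gamma\ge\lambda$. Then there is a deterministic oracle that executes any $U$ operations in total time $O((m+U)\tau)$, plus $O(\mathsf{sol})$ per reported path, and uses $O(m+\tau)$ space, where $\tau=2^{O(\sqrt{\log n\log\Gamma})}$.*

### 2.2 Tools

**Divisions.** Bonnet, Korhonen, Le, Li and Masařík [BKL+26, Theorem 1] give a deterministic algorithm for simple $K_h$-minor-free graphs with $\nu$ vertices. In time $h^{O(1)}\nu$, it finds $h^{O(1)}\sqrt\nu$ vertices whose removal leaves components with at most $2\nu/3$ vertices. We apply it recursively, as in [Fre87]. In a partition of the edges into parts, a *boundary vertex* is a vertex incident to more than one part.

**Lemma 2.** *There is $\sigma=h^{O(1)}$ with the following property. For $r\ge\sigma^2$, the edges of a $K_h$-minor-free graph with $M\le n^2$ edges can be partitioned, in time $M(h\log n)^{O(1)}$, into parts with at most $r$ edges. The number of boundary vertices, summed over the parts, is at most $\sigma M\log n/\sqrt r$.*

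*Proof.* Consider a set of $M'>r$ edges and subdivide each by a midpoint. The result is simple and $K_h$-minor-free, and has $\nu\in[M',3M']$ vertices. Find a separator $Y$ with $|Y|\le\sigma_0\sqrt{M'}$, where $\sigma_0=h^{O(1)}$. Group the components into two sides with at most $2\nu/3$ vertices each.

Each side has at least $\nu/3-|Y|$ vertices. A side with $j$ midpoints has at most $3j+2|Y|$ vertices. So each side has at least $M'/9-|Y|\ge M'/10$ midpoints, provided $\sigma\ge90\sigma_0$.

Split the edges into those with midpoint in the first side and the rest, and recurse. A vertex shared by the two sets is in $Y$ or adjacent to a midpoint in $Y$, so there are at most $2|Y|\le 2\sigma_0M'/\sqrt r$ such vertices. The recursion has depth $O(\log n)$. A vertex that ends in $j\ge2$ parts is shared in $j-1\ge j/2$ splits, which gives the bound. ∎

**Routing in expanders.** Call a graph *$\alpha$-expanding* if $|Y|\ge\alpha\min(|A|,|B|)$ for every partition $(A,Y,B)$ of its vertices with no edge between $A$ and $B$. We use the approximate max-flow min-cut theorem for uniform demands and vertex capacities.

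**Lemma 3** ([LR99]; see also [FHL08])**.** *Let $I$ be an $\alpha$-expanding graph with $a\ge2$ vertices, where $0<\alpha\le1$. Each ordered pair of vertices can be given a distribution on the paths joining it so that, for a uniformly random pair, each vertex lies on the sampled path with probability $O(\log a/(\alpha a))$.*

**Organization.** Our kernel structure adds a shortest free path whenever the distance between two distinguished vertices is not preserved well enough. Section 3 shows that only a near-linear number of paths can be added in this way. These paths could still cross quadratically often. To prevent this, the structure of Section 4 places a *center* wherever many paths come close together, and later paths stay away from it. Centers cause new paths, and paths cause new centers; Section 5 shows that both counts stay near-linear. Section 6 states the resulting oracles, Section 7 gives the lower bound, and Section 8 proves Lemma 1.

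## 3 Irredundant Paths

Let $1/\eta$ be a positive integer and let $Z$ be a set of vertices of a piece $R$. A *$Z$-path* has two distinct ends in $Z$ and no internal vertex in $Z$. A sequence $Q_1,Q_2,\dots$ of $Z$-paths is *irredundant* if, for every $j$, the union $Q_1\cup\dots\cup Q_{j-1}$ contains no $Z$-path of length at most $(1+\eta)|Q_j|$ joining the ends of $Q_j$. The $Q_j$ need not be shortest paths.

**Lemma 4.** *There is an integer $C=O(h^4\ell^5/\eta^2)$ such that every irredundant sequence of $Z$-paths in a piece has at most $C|Z|$ members.*

Each member contains an edge that no earlier member contains, so there are at most $n^2$ members. Subsequences of an irredundant sequence are irredundant, and the lengths fall into $\ell$ intervals of the form $[D,2D)$. It therefore suffices to consider an irredundant sequence $\mathcal Q$ of $p\ge2$ paths with lengths in $[D,2D)$, and to prove
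$$p=O(h^4\eta^{-2}\log^4p)\,|Z|.\tag{1}$$

For $\mathcal A\subseteq\mathcal Q$, let $\kappa(\mathcal A)$ be the number of distinct ends of its members. Let $I(\mathcal A)$ be the graph on $\mathcal A$ in which two paths are adjacent if they share a vertex.

### 3.1 Counting Intersections

**Claim 1.** *The graph $I(\mathcal A)$ has at most $38|\mathcal A|\kappa(\mathcal A)/\eta^2$ edges.*

*Proof.* Write $\kappa=\kappa(\mathcal A)$ and fix $Q\in\mathcal A$. We count the later members of $\mathcal A$ that meet $Q$. Such a member shares either an end or an internal vertex with $Q$.

Among paths with the same two ends, each is shorter than the previous one by a factor greater than $1+\eta$. Since $(1+\eta)^{1/\eta}\ge2$, there are at most $1/\eta$ of them. So at most $2\kappa/\eta$ members share an end with $Q$.

Let $\mu=\eta D/3$. Partition the internal vertices of $Q$ into at most $6/\eta$ subpaths of length less than $\mu$, and fix one such subpath $\pi$. For each later member $Q'$ meeting $\pi$, with ends $u$ and $v$, choose a common vertex $y$ and give $Q'$ the two labels
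$$\bigl(u,\lfloor |Q'[u,y]|/\mu\rfloor\bigr)\quad\text{and}\quad\bigl(v,\lfloor |Q'[y,v]|/\mu\rfloor\bigr).$$
There are at most $6\kappa/\eta$ possible labels.

Suppose both labels of $Q'$ were already given to earlier paths. Follow the first of these from $u$ to $\pi$, walk along $\pi$, and follow the second to $v$. This walk lies in members earlier than $Q'$ and has no internal vertex in $Z$. Its length is at most $|Q'|+3\mu\le(1+\eta)|Q'|$, contradicting irredundancy.

So each $Q'$ brings a new label, and at most $6\kappa/\eta$ later members meet $\pi$. In total, $Q$ meets at most $2\kappa/\eta+36\kappa/\eta^2$ later members. ∎

**Claim 2.** *There is a nonempty $\mathcal A\subseteq\mathcal Q$ such that $|\mathcal A|/\kappa(\mathcal A)\ge p/(2|Z|)$ and $I(\mathcal A)$ is $1/(2\log p)$-expanding.*

*Proof.* Let $\xi=1/\log p$, and choose a nonempty $\mathcal A$ maximizing $|\mathcal A|^{1-\xi}/\kappa(\mathcal A)$. Comparing with $\mathcal Q$ and using $p^\xi=2$ gives the first property.

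Let $(\mathcal A_1,\mathcal Y,\mathcal A_2)$ be a partition of $\mathcal A$ with no edge between $\mathcal A_1$ and $\mathcal A_2$. Write $a=|\mathcal A|$ and $a_i=|\mathcal A_i|$, and assume $1\le a_1\le a_2$. The two families have no common end, so $\kappa(\mathcal A_1)+\kappa(\mathcal A_2)\le\kappa(\mathcal A)$. Maximality then gives $a_1^{1-\xi}+a_2^{1-\xi}\le a^{1-\xi}$. Multiplying by $a^\xi$ and using $a\ge2a_1$, we get $2^\xi a_1+a_2\le a$. Hence $|\mathcal Y|\ge(2^\xi-1)a_1\ge\xi a_1/2$. ∎

### 3.2 Construction of a Clique Minor

*Proof of Lemma 4.* Take $\mathcal A$ from Claim 2, with $a=|\mathcal A|$ and $\kappa=\kappa(\mathcal A)$. If $a=1$, then (1) holds. Otherwise apply Lemma 3 to $I(\mathcal A)$. Each member lies on the sampled path with probability at most $\gamma=O(\log^2p/a)$.

Choose independent uniformly random members $x_i$ for $1\le i\le h$, and $y_{ij}$ for all ordered pairs $i\ne j$. Independently sample a path of $I(\mathcal A)$ for each pair $(x_i,y_{ij})$, and for each pair $(y_{ij},y_{ji})$ with $i<j$. The *trace* of a sampled path is the union of the members of $\mathcal A$ on it. It is a connected subgraph of $R$.

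Call two sampled paths *unrelated* if their ends are four different random variables. Unrelated paths are independent. Their traces meet only if the paths contain equal or adjacent vertices of $I(\mathcal A)$. By Claim 1, this has probability at most
$$\gamma^2\left(a+76a\kappa/\eta^2\right)=O\!\left(\frac{\kappa\log^4p}{a\eta^2}\right).$$
There are fewer than $2h^4$ unrelated pairs. So if $a/\kappa$ exceeds a large constant times $h^4\eta^{-2}\log^4p$, there is an outcome in which all unrelated pairs have disjoint traces.

In that outcome, let $A_i$ be the union of the traces of the pairs $(x_i,y_{ij})$ over all $j\ne i$. The $A_i$ are connected and pairwise disjoint. The trace of $(y_{ij},y_{ji})$ meets $A_i$ and $A_j$. It avoids every other $A_{i'}$ and every other trace of this second kind. These subgraphs yield a $K_h$ minor of $R$, a contradiction. Thus $p/(2|Z|)\le a/\kappa=O(h^4\eta^{-2}\log^4p)$, which is (1). ∎

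## 4 Kernel Structure

Let $R$ be a piece with $r$ edges. Set
$$\eta=\frac{\delta}{\ell+1},\qquad \theta=\frac{\eta}{16},\qquad \rho_i=\theta2^i\ \ (0\le i<\ell),\qquad \Delta=\frac{4C\ell}{\theta},$$
where $C$ comes from Lemma 4. The length we allow for a pair at distance $d$ is
$$g(d)=(1+\eta)d+\eta\sum_{i=0}^{\ell-1}\max(0,d-2^i).$$
The slope of $g$ lies between $1+\eta$ and $1+\delta\le2$, so $(1+\eta)d\le g(d)\le(1+\delta)d$. Each summand is superadditive, and the $i$-th gains exactly $2^i$ when both arguments are at least $2^i$. Hence
$$g(a)+g(b)+\eta2^i\le g(a+b)\qquad\text{whenever } a,b\ge2^i.\tag{2}$$

We number the edges and break ties between paths of equal length by the sum of $2^j$ over the numbers $j$ of their edges. The shortest free path between two vertices is then unique, and its subpaths are shortest free paths as well.

### 4.1 Data Structure

We keep a list of paths called *routes* and a set of vertices called *centers*. Both start empty and only grow. A route stays in the list even if some of its vertices are promoted or some of its edges are deleted. Let $H$ be the union of the routes without the deleted edges. A *portal* is a terminal or a center. A center is open when it is created and stays open unless it is promoted.

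An internal vertex $y$ of a route $P$ from $u$ to $v$ has *class $i$* on $P$ if
$$2^i\le\min(|P[u,y]|,|P[y,v]|)<2^{i+1}.$$
For an open vertex $x$, the ball $B(x,\rho)$ is the set of open vertices $y$ with $\hat d(x,y)\le\rho$. Balls only shrink over time, and edge deletions do not affect them. The *$i$-load* of $x$ is the number of routes with a class-$i$ vertex in $B(x,\rho_i)$.

Two distinct portals $u,v$ form a *violating pair* if $\hat d(u,v)<\infty$ and $\hat d_H(u,v)>g(\hat d(u,v))$. Initially and after each operation, we apply the following rules until neither applies.

- **Rule 1.** If an open vertex $x$ has $i$-load at least $\Delta$ and $B(x,3\rho_i)$ contains no center, make $x$ a center. We call $i$ its *index*.
- **Rule 2.** If Rule 1 does not apply, choose a violating pair $u,v$ with minimum $\hat d(u,v)$. Append the shortest free path between $u$ and $v$ to the list of routes.

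Every new route adds an edge to $H$, and each edge enters $H$ at most once. So Rule 2 is applied at most $r$ times in total, and Rule 1 at most $2r$ times. There are at most $3r$ operations. The total time is therefore $\mathrm{poly}(r,\ell)$.

**Lemma 5.** *When a route $P$ is appended, no class-$i$ vertex $y$ of $P$ has a center in $B(y,4\rho_i)$.*

*Proof.* Let $u,v$ be the ends of $P$, and let $a=|P[u,y]|$ and $b=|P[y,v]|$. Both are at least $2^i$. Put $e=4\rho_i=\eta2^i/4$, and suppose $B(y,e)$ contains a center $x$. Then
$$\hat d(u,x)\le a+e<a+b,\qquad \hat d(x,v)\le b+e<a+b.$$
As $\hat d(u,v)=a+b$, the center $x$ differs from $u$ and $v$. By the choice in Rule 2, neither $u,x$ nor $x,v$ is violating. Since $x$ is open, (2) gives
$$\hat d_H(u,v)\le g(a+e)+g(b+e)\le g(a)+g(b)+4e\le g(a+b).$$
So $u,v$ is not violating, a contradiction. ∎

**Lemma 6.** *At all times, every open vertex has $i$-load at most $\Delta$ for each $i$. Every vertex is internal to at most $\Delta\ell$ routes.*

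*Proof.* A load grows only when a route is appended, and then by at most one. Suppose $x$ has $i$-load $\Delta$ just before a route is appended. Rule 1 does not apply, so $B(x,3\rho_i)$ contains a center. By Lemma 5, the new route has no class-$i$ vertex in $B(x,\rho_i)$. This proves the first statement.

For the second, consider the moment just after the last route with internal vertex $y$ is appended. Then $y$ is open, and every route with internal vertex $y$ counts towards one of the $\ell$ loads of $y$. ∎

### 4.2 Computation of the Kernel

Let $H^*$ be the union of all routes, deleted edges included. A *node* is a portal or a vertex of degree at least three in $H^*$. The set of nodes only grows. Cutting the routes at the nodes produces subpaths that we call *arcs*.

Internal vertices of arcs are open and have degree two in $H^*$. Hence distinct arcs are edge-disjoint, and no internal vertex of one lies on another. A deleted edge of $H^*$ is an arc by itself, because its ends are terminals.

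Let $J$ be the set of arcs other than the deleted edges. It satisfies (K1). Every path of $H$ between terminals is a concatenation of members of $J$, and no pair is violating once the rules stop. Since $g(d)\le(1+\delta)d$, it also satisfies (K2). After each operation we recompute $J$ and report the difference.

## 5 Recourse of the Kernel Structure

Fix a moment. Unless stated otherwise, open vertices and balls refer to this moment. Let $k$ be as in Definition 2, let $p$ be the number of routes, and let $z$ be the number of centers.

The class-$i$ vertices of a route can be partitioned into at most $2/\theta$ subpaths of length less than $\rho_i$, namely $1/\theta$ on each side of its middle. Remove the terminals from these subpaths, and call the remaining subpaths *fragments of class $i$*. All vertices of a fragment are open, and every open internal vertex of a route lies in exactly one fragment of that route. By Lemma 6, the number $q$ of fragments satisfies
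$$q\le 2\ell p/\theta+\Delta\ell k.\tag{3}$$

### 5.1 Centers and Routes

**Lemma 7.** $z\le\ell k+q/\Delta$.

*Proof.* A center $x$ of index $i$ becomes *spoiled* the first time after its creation that a vertex of $B(x,\rho_i)$ is promoted. Until then, $x$ is open and this ball does not change.

Two unspoiled centers $x,x'$ of the same index $i$ satisfy $\hat d(x,x')>3\rho_i$. This held when the later one was created, and distances do not decrease. Their balls of radius $\rho_i$ are therefore disjoint, so each promotion spoils at most one center of each index. Hence at most $\ell k$ centers are spoiled.

The ball $B(x,\rho_i)$ of an unspoiled center of index $i$ meets at least $\Delta$ fragments of class $i$. Such a fragment is shorter than $\rho_i$, so it cannot meet the balls of two unspoiled centers of index $i$. Hence at most $q/\Delta$ centers are unspoiled. ∎

**Lemma 8.** $p\le k+C(k+z)$.

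*Proof.* Let $Z$ be the present set of portals, so $|Z|\le k+z$. Cutting a route at its vertices in $Z$ produces $Z$-paths, which we call its *links*.

Consider the time just before a route $P$ was appended. Some link $Q$ of $P$ then had ends at $\hat d_H$-distance greater than $(1+\eta)|Q|$. Otherwise we could replace every link by a free path of $H$ and join these paths at internal vertices of $P$, which were open at that time. This would give a free walk of length at most $(1+\eta)|P|\le g(|P|)$, so the ends of $P$ would not have been violating. Choose one such link as the *witness* of $P$.

Both ends of a deleted edge lie in $Z$, so a link containing a deleted edge consists of that edge alone. An edge is a witness at most once, because afterwards it belongs to $H$ until it is deleted. Discard these witnesses, of which there are at most $k$.

Each remaining witness has belonged to $H$ ever since its route was appended. Its internal vertices are outside $Z$, so they have been open throughout. A $Z$-path in the union of earlier remaining witnesses was therefore a free path of $H$ when the next witness appeared. Thus the remaining witnesses, in chronological order, form an irredundant sequence in the initial piece. Lemma 4 bounds their number by $C|Z|$. ∎

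By Lemma 7, inequality (3) and the choice of $\Delta$, we have $z\le2\ell k+p/(2C)$. Lemma 8 then gives $p\le k+Ck+2C\ell k+p/2$. It follows that
$$p\le8C\ell k,\qquad z\le6\ell k,\qquad q\le5\Delta\ell k.\tag{4}$$

### 5.2 Branch Vertices

**Lemma 9.** *At most $4\Delta\ell q$ nodes are not portals.*

*Proof.* We begin with an observation. Let $y,y'$ lie on two routes $P,P'$, and suppose all vertices of $P[y,y']$ are open. Then $P[y,y']$ has always been a free path, in particular when $P'$ was appended. Therefore
$$|P'[y,y']|\le|P[y,y']|.\tag{5}$$
If all vertices of $P'[y,y']$ are open too, then the two subpaths coincide, by symmetry and the tie-breaking rule.

Let $y$ be a node that is not a portal. It is open and internal to every route containing it. As it has degree at least three in $H^*$, we can choose two routes $P,P'$ through $y$ that do not use the same two edges at $y$. Let $\varphi$ and $\varphi'$ be their fragments containing $y$. Among the ends of these two fragments, choose an end $a$ nearest to $y$, measured along its own fragment. Name the routes so that $a$ is an end of $\varphi$, and charge $y$ to the triple $(\varphi,a,P')$.

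If $\varphi'$ has class $i$, then $\hat d(a,y)\le|\varphi'|<\rho_i$. So $P'$ counts towards the $i$-load of $a$. By Lemma 6, at most $2q\cdot\Delta\ell$ triples are charged.

It remains to show that a triple is charged at most twice. Suppose $y_1,y_2,y_3$ are charged to $(\varphi,a,P')$ and appear in this order along $\varphi$, starting from $a$. If $P'[y_1,y_3]$ contained a vertex that is not open, the fragment of $P'$ through $y_3$ would end before reaching $y_1$. By (5), its end would be at distance less than
$$|P'[y_1,y_3]|\le|P[y_1,y_3]|\le|P[a,y_3]|$$
from $y_3$, contradicting the choice of $a$ for $y_3$. So all vertices of $P'[y_1,y_3]$ are open, and this subpath equals $P[y_1,y_3]$. Then $P$ and $P'$ use the same two edges at $y_2$, a contradiction. ∎

**Theorem 1.** *There is a kernel structure with recourse $\lambda^{O(1)}$.*

*Proof.* Section 4 gives the kernel and the time bound. By (4) and Lemma 9, there are $O(\Delta^2\ell^2k)$ nodes. Each is internal to at most $\Delta\ell$ routes, so there are $O(\Delta^3\ell^3k)$ arcs.

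As time passes, an arc is only ever cut into smaller arcs. The arcs that have existed so far, viewed as edge sets, thus form a laminar family in which every member is a union of present arcs. This family has at most twice as many members as there are present arcs. Each member enters $J$ at most once and leaves it at most once. The recourse is therefore $O(\Delta^3\ell^3)=\lambda^{O(1)}$. ∎

## 6 Distance and Shortest-Path Oracles

Theorem 1 and Lemma 1 together give our main result.

**Theorem 2.** *Let $G$ be an undirected graph with $n$ vertices and integer lengths in $[1,W]$ that is $K_h$-minor-free and has at most $m$ edges at all times. There is a deterministic oracle supporting edge insertions and deletions, vertex failures and recoveries, and $(1+\varepsilon)$-approximate distance and shortest-path queries in $G-F$. It executes any $U$ operations in total time $O((m+U)\tau)$, preprocessing included, where*
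$$\tau=2^{O\left(\sqrt{\log n\,\cdot\,\log(h\log(nW)/\varepsilon)}\right)}.$$
*Each reported path takes additional time $O(\mathsf{sol})$, and the space is $O(m+\tau)$.*

Since the oracle is deterministic, the operations may depend on its earlier answers.

**Fault-tolerant queries.** A query $(s,t,F)$ in the model of [CSO23] can be answered by failing the vertices of $F$, asking for the pair $s,t$, and recovering $F$. This takes amortized time $O((|F|+1)\tau)$, with no bound on $|F|$ fixed in advance.

## 7 Lower Bound

In the OuMv problem we are given an $N'\times N'$ Boolean matrix $M$ and then $N'$ pairs of Boolean vectors $(u,v)$. We must output $u^{\mathsf T}Mv$ before seeing the next pair. The online matrix-vector (OMv) conjecture implies that this cannot be done in total time $O(N'^{\,3-\gamma})$ for any constant $\gamma>0$ [HKNS15].

**Theorem 3.** *Let $G_1,G_2,\dots$ be any graphs such that $G_N$, together with the branch sets of a $K_{2N+2}$ minor, can be constructed in time $N^{O(1)}$. Let $c$ and $\gamma>0$ be constants. Suppose that, for all integer lengths in $[1,15|V(G_N)|]$, some oracle executes any $U$ vertex failures, recoveries and $3/2$-approximate distance queries on $G_N$ in total time $O(N^c+UN^{1-\gamma})$. Then the OMv conjecture is false.*

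*Proof.* First let $M$ be an $N\times N$ matrix, and let $n=|V(G_N)|$. Name the branch sets $C_s,A_1,\dots,A_N,B_1,\dots,B_N,C_t$, and choose $s\in C_s$ and $t\in C_t$. Give length $1$ to the edges of a spanning tree of each branch set. Select one edge between $C_s$ and each $A_i$, one between each $B_j$ and $C_t$, and one between $A_i$ and $B_j$ whenever $M_{ij}=1$. Give the selected edges length $3n$, and all remaining edges length $15n$.

Given $(u,v)$, for each $i$ with $u_i=0$ fail the end in $A_i$ of the selected edge from $C_s$. For each $j$ with $v_j=0$ fail the end in $B_j$ of the selected edge to $C_t$. Query the distance between $s$ and $t$, and recover the failed vertices.

If $u^{\mathsf T}Mv=1$, the distance is less than $10n$, so the answer is less than $15n$. Conversely, a path shorter than $15n$ uses only tree edges and at most four selected edges. Selected edges join consecutive layers among $C_s$, $\bigcup A_i$, $\bigcup B_j$ and $C_t$. By parity the path uses exactly three of them, and it certifies $u_i=M_{ij}=v_j=1$ for some $i,j$. So $O(N)$ operations determine $u^{\mathsf T}Mv$.

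We may assume that $\gamma\le1$, that $c\ge2$, and that $G_N$ is constructed in time $O(N^c)$. For an instance of dimension $N'$, let $N=\lceil N'^{\,1/c}\rceil$. Pad the matrix with zeros, tile it by $N\times N$ blocks, and use one oracle per block. The total time is
$$O\bigl((N'/N)^2(N^c+N'N^{2-\gamma})\bigr)=O(N'^{\,3-\gamma/c}).\qquad∎$$

## 8 Proof of the Generalization Lemma

We maintain graphs $G=G_0,G_1,\dots,G_L$ of decreasing size. All have the vertex set of $G$ and the same failed vertices, and isolated vertices are not stored. Set
$$\beta=2^{\lceil\sqrt{\log m\log\Gamma}\rceil},\qquad M_j=m/\beta^j,\qquad r=(4\sigma\Gamma\beta\lceil\log n\rceil)^2,\qquad c_j=\frac{M_{j+1}}{8\Gamma}.$$
Let $L$ be the least index with $M_L\le16\Gamma\beta$. Then $L\le\sqrt{\log m/\log\Gamma}$. If $L=0$, running Dijkstra's algorithm for each query meets the bound. So assume $L\ge1$. In this case $M_j>16\Gamma$ for all $j\le L$, and $\Gamma\le\beta$. In particular, $\mathrm{poly}(r,\ell)=2^{O(\sqrt{\log n\log\Gamma})}$.

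### 8.1 Data Structure

An operation *names* at most two vertices: the ends of an edge, a failing or recovering vertex, or the two query vertices. For $0\le j<L$, *level $j$* derives $G_{j+1}$ from $G_j$ and works in *phases*.

At the start of a phase, we divide $G_j$ into pieces by Lemma 2. The terminals of level $j$ are the boundary vertices, the vertices named by the current operation, and the vertices in no piece. Any other vertex is blocked if it is failed, and open otherwise. We start a kernel structure on each piece.

During the phase, the level serves three kinds of *requests*.

- **Mark $v$.** If $v$ is not a terminal, promote it in its unique piece.
- **Insert $e$.** Mark the ends of $e$, and store $e$ as a *loose* edge outside the pieces.
- **Delete $e$.** Mark the ends of $e$, and remove $e$ from its piece or from the loose edges.

The graph $G_{j+1}$ consists of the loose edges and the kernels of all pieces.

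To process an operation, we first apply its edge change, if any, to $G_0$. We then visit the levels $j=0,1,\dots,L-1$. The *batch* for level $j$ consists of marks for the named vertices and the changes just made to $G_j$.

- If the batch would bring the number of requests in the current phase above $c_j$, we start new phases at levels $j,\dots,L-1$, in this order, and end the visit.
- Otherwise we serve the batch and record the changes to $G_{j+1}$.

The named vertices are now terminals at every level. For a failure or recovery, we change the status of the vertex. For a query, we run Dijkstra's algorithm on $G_L-F$.

### 8.2 Correctness

A vertex changes status only while it is a terminal at every level. So at each level, a vertex that is not a terminal is open exactly when it is active.

An internal vertex of a kernel edge is not a terminal. It therefore belongs to only one piece and is incident to no loose edge. By (K1), the edges of $G_{j+1}$ are edge-disjoint paths of $G_j$, and no internal vertex of one lies on another. By induction, after each operation a subdivision of $G_j$ is a subgraph of $G$, with the same lengths. Hence $G_j$ is $K_h$-minor-free, has at most $m$ edges, and has all paths shorter than $2^\ell$. So the parts of each division are pieces in the sense of Section 2.1.

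**Claim 3.** *If $s$ and $t$ are active terminals of level $j$, then*
$$d_{G_j-F}(s,t)\le d_{G_{j+1}-F}(s,t)\le(1+\delta)\,d_{G_j-F}(s,t).$$

*Proof.* Internal vertices of kernel edges are open, hence active. So a path of $G_{j+1}-F$ expands to a path of $G_j-F$ of the same length. For the second inequality, cut a shortest path of $G_j-F$ at the terminals. Each part is a loose edge or a free path between two terminals of one piece. Keep the loose edges and replace the other parts using (K2). The replacements are free, so they avoid $F$. ∎

Since $L\le2\log n$, the stretch of a query is at most $(1+\delta)^L\le e^{\varepsilon/2}\le1+\varepsilon$.

### 8.3 Time and Space

**Claim 4.** *The graph $G_j$ has at most $M_j$ edges. During one phase of level $j$, at most $M_{j+1}$ edges are inserted into or deleted from $G_{j+1}$, initial edges included.*

*Proof.* The first statement holds for $j=0$, and the second statement for $j$ implies the first for $j+1$. So assume that $G_j$ has at most $M_j$ edges when the phase starts. By Lemma 2, the number of boundary vertices summed over the pieces is at most $M_{j+1}/(4\Gamma)$. The named vertices add at most two terminals. Each request adds at most two terminals and deletes at most one edge. The number of changes, counting loose edges, is thus at most
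$$\Gamma\Bigl(\frac{M_{j+1}}{4\Gamma}+2+3c_j\Bigr)+c_j\le M_{j+1}\Bigl(\frac14+\frac18+\frac38+\frac18\Bigr)\le M_{j+1}.\qquad∎$$

**Time.** A phase of level $j$ takes time $M_j\cdot\mathrm{poly}(r,\ell)$, including the work of preparing batches for the next level. Let $N_j$ be the number of phases of level $j$, and put $w_j=N_jM_j$.

Level $0$ is issued at most $3U$ requests. By Claim 4, level $j\ge1$ is issued at most $N_{j-1}M_j+2U=w_{j-1}/\beta+2U$ requests. A phase of level $j$ starts at initialization, or together with a phase of level $j-1$, or after more than $c_j$ requests were issued to the preceding phase. Since $M_j/c_j=8\Gamma\beta$, we obtain
$$w_0\le m+24\Gamma\beta U,\qquad w_j\le\frac{w_{j-1}}{\beta}+8\Gamma\beta\Bigl(\frac{w_{j-1}}{\beta}+2U\Bigr)\le9\Gamma w_{j-1}+16\Gamma\beta U.$$
Hence $w_j\le(10\Gamma)^j(m+24\Gamma\beta U)$. Moreover $(10\Gamma)^L=2^{O(\sqrt{\log n\log\Gamma})}$, and $G_L$ has at most $16\Gamma\beta$ edges. The total time is $O((m+U)\tau)$.

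**Space.** For each piece we store only its initial state, the list of its operations, and its current kernel. These take space linear in the size of the piece. When the piece receives an operation, we replay the deterministic kernel structure from the beginning, which multiplies the time by $O(r)$. The space is $O(\sum_jM_j)=O(m)$, plus a workspace of size $\mathrm{poly}(r,\ell)$.

**Reporting paths.** Each edge of $G_{j+1}$ stores the list of edges of $G_j$ on its path. If this list has a single entry, we store instead a pointer to the first edge below it that is an edge of $G$ or has a longer list. We expand the path found in $G_L-F$ recursively. Every list we expand has at least two entries, so this takes time $O(\mathsf{sol})$. This completes the proof of Lemma 1. ∎

## 9 Conclusion

We showed that graphs with no clique minor larger than $n^{o(1)}$ admit $(1+\varepsilon)$-approximate distance and shortest-path oracles with subpolynomial amortized time, under edge updates and vertex failures. Under the OMv conjecture, clique minors of polynomial size rule this out.

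Three questions remain. Our time bound is not polylogarithmic, because the recourse is multiplied across the levels of Section 8; can this loss be avoided? One promotion can change many kernel edges; can the amortized bound be made worst-case? Finally, our rerouting through centers uses symmetric distances, and we do not know whether the result extends to directed graphs.
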